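\documentclass[12pt, reqno]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Homological finiteness of Goeritz groups and min-max theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use min-max theory to show that the Goeritz group of a strongly irreducible Heegaard splitting of a closed hyperbolic three-manifold is of type $FP$. In particular, the space of surfaces isotopic to the Heegaard surface has finitely generated homology. Finite generation of the group was proved earlier by Iguchi.
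\end{abstract}

\maketitle

\section{Introduction}

In 1933, L. Goeritz \cite{Goe} found finitely many generators for the group of symmetries of the genus $2$ Heegaard splitting of $\mathbb{S}^3$. For a Heegaard surface $\Sigma$ in any closed orientable three-manifold $M$, the corresponding group is
\[
\MCG(M,\Sigma)=\pi_0\Diff(M,\Sigma).
\]
Its elements that preserve both handlebodies and are isotopic to the identity in $M$ form the \emph{(oriented) Goeritz group} $\Gamma(M,\Sigma)$. Minsky asked when $\MCG(M,\Sigma)$ is finite, and when it is finitely generated (see \cite{Gor}).

Namazi \cite{N} proved that the group is finite when the Hempel distance of $\Sigma$ is large. Johnson \cite{J} showed that distance $4$ suffices, and distance $3$ is treated in a preprint of Zou \cite{Z}. Finite presentations are known for reducible splittings of genus $2$ (Cho-Koda \cite{CK}) and for once-stabilized splittings of high distance (Iguchi \cite{I2}). Iguchi \cite{I3} has also recently given a proof of Powell's conjecture on generators for the splittings of $\mathbb{S}^3$.

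The splittings of distance at least $2$ are called \emph{strongly irreducible}. By Casson-Gordon \cite{CGo}, they include all irreducible splittings of non-Haken manifolds. Their groups can be infinite (\cite{JR}, \cite{IK}). For example, if a hyperbolic manifold has an open book whose page is a once-punctured torus, then spinning the book gives an element of infinite order for the associated genus $2$ splitting. Building on work of Colding-Gabai-Ketover \cite{CGK}, Iguchi proved:

\begin{thm}[Iguchi \cite{I1}]\label{iguchi}
If $\Sigma$ is a strongly irreducible Heegaard surface in a closed orientable hyperbolic three-manifold $M$, then $\MCG(M,\Sigma)$ is finitely generated.
\end{thm}

Finite generation is the first of a sequence of conditions. A group $G$ is \emph{of type $FP_n$} if the $\Z G$-module $\Z$ has a projective resolution that is finitely generated in degrees at most $n$. It is \emph{of type $FP_\infty$} if this holds for every $n$, and \emph{of type $FP$} if there is a resolution of finite length by finitely generated projectives. Type $FP_1$ is finite generation. Mapping class groups of surfaces and of Haken manifolds are virtually of type $FP$ (Harer \cite{Har}, McCullough \cite{Mc}), and Minsky's question has an evident continuation:

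\begin{ques}\label{question}
Does $\MCG(M,\Sigma)$ satisfy the higher finiteness conditions? In particular, is its homology finitely generated in every degree?
\end{ques}

This does not follow formally from Theorem \ref{iguchi}. Surface mapping class groups contain products of free groups, and hence finitely generated subgroups whose $H_2$ is infinitely generated. To our knowledge even $FP_2$ was unknown in the setting of Theorem \ref{iguchi}. We answer Question \ref{question} in that setting, in all degrees.

\begin{thm}[Homological finiteness]\label{main}
Let $\Sigma$ be a strongly irreducible Heegaard surface in a closed orientable hyperbolic three-manifold $M$. Then $\Gamma(M,\Sigma)$ is of type $FP$, and $\MCG(M,\Sigma)$ is of type $FP_\infty$. The space of cooriented surfaces isotopic to $\Sigma$ has finitely generated total homology.
\end{thm}

By \cite{CGo}, the theorem applies to every irreducible Heegaard splitting of a closed orientable non-Haken hyperbolic manifold.

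The method comes from Ketover-Liokumovich's proof of the Smale conjecture for lens spaces \cite{KL}. They add a sweepout parameter to a family of Heegaard tori and pull the enlarged family tight. A Lusternik-Schnirelman argument, modeled on one of Marques-Neves \cite{MN}, then shows that the homology class of the original family is carried by tori close to Clifford tori. The thin ``filigree" of these tori is removed afterwards by topological means.

They identify the limiting surfaces by means of the Lawson conjecture. No such classification exists in a hyperbolic manifold, but the Gauss equation bounds the area of minimal surfaces of bounded genus. As a result, every family of sweepouts can be pushed below one fixed area, whatever its number of parameters. We apply this to a single noncompact family, parameterized by a classifying space for $\Gamma=\Gamma(M,\Sigma)$. Each sweepout begins with a tiny meridian of one handlebody and ends with a tiny meridian of the other. By strong irreducibility it must pass through a \emph{thick} surface, one without tiny essential loops. The Lusternik-Schnirelman argument turns this into the statement that thick surfaces of bounded area detect every cohomology class of $\Gamma$, with arbitrary twisted coefficients. After discarding filigree, we find that their conformal structures lie in a compact subset of Teichm\"uller space modulo $\Gamma$. A criterion of Bieri-Eckmann and Brown finishes the proof.

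For a single path of Heegaard surfaces, the combination of an area bound with thickness is due to Colding-Gabai-Ketover \cite{CGK}, and it is the basis of \cite{I1}. Labeling surfaces by the side to which they compress goes back to Rubinstein-Scharlemann \cite{RS}.

We do not prove that $\Gamma$ is finitely presented. In \cite{KL} the Hurewicz theorem converts homology into homotopy, which is not possible here, and Bestvina-Brady \cite{BB} constructed groups of type $FP$ with no finite presentation. So we leave open:

\begin{conj}
In the setting of Theorem \ref{main}, $\MCG(M,\Sigma)$ is finitely presented.
\end{conj}

Section \ref{space} reduces Theorem \ref{main} to a statement about a quotient of Teichm\"uller space. Section \ref{minmaxsection} recalls the min-max theorem and derives the area bound. Section \ref{mainsection} constructs the family of sweepouts and pulls it tight. Section \ref{lssection} contains the Lusternik-Schnirelman argument, and Section \ref{filigree} the compactness of thick surfaces. The algebraic criterion is proved in the Appendix.

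\section{The space of Heegaard surfaces}\label{space}

From now on $M$ is a closed oriented hyperbolic three-manifold and $M=V\cup_\Sigma W$ is a Heegaard splitting of genus $g$. The map $\pi_1(\Sigma)\to\pi_1(M)$ is onto, so $g\geq2$. A \emph{meridian} of a handlebody is an essential simple closed curve on its boundary that bounds a disk in the handlebody. We assume that the splitting is strongly irreducible: every meridian of $V$ meets every meridian of $W$.

\subsection{The Goeritz group as a fundamental group}
Let $\Diff_0$ denote the identity component of a diffeomorphism group. Let $\mathcal{E}$ be the space of embeddings $\phi|_\Sigma$ with $\phi\in\Diff_0(M)$, and let $\HH$ be the space of cooriented surfaces $S=\phi(\Sigma)$. Both carry the smooth topology. We write $V_S=\phi(V)$ and $W_S=\phi(W)$. The maps $\Diff_0(M)\to\mathcal{E}\to\HH$ are fiber bundles (see \cite{HKMR}).

We need two theorems on diffeomorphism groups. By Hatcher (\cite{H1}, \cite{H2}), the group of diffeomorphisms of a handlebody that fix its boundary pointwise is contractible. By Gabai \cite{G}, the inclusion of the finite group $\mathrm{Isom}(M)$ in $\Diff(M)$ is a homotopy equivalence. The first shows that restriction to $\Sigma$ embeds $\Gamma=\Gamma(M,\Sigma)$ in the mapping class group $\Mod(\Sigma)$. The second shows that $\Gamma$ has finite index in $\MCG(M,\Sigma)$.

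\begin{prop}[cf. Johnson-McCullough \cite{JM}]\label{kpi}
The space $\widetilde{\HH}=\mathcal{E}/\Diff_0(\Sigma)$ is weakly contractible, and $\widetilde{\HH}\to\HH$ is a regular covering with deck group $\Gamma$.
\end{prop}

\begin{proof}
The bundle $\Diff_0(M)\to\mathcal{E}$ has contractible total space by Gabai's theorem and weakly contractible fiber by Hatcher's. So $\mathcal{E}$ is weakly contractible. The same holds for $\widetilde{\HH}$, because $\Diff_0(\Sigma)$ is contractible \cite{EE}. Finally, $\mathcal{E}\to\HH$ is a principal bundle for the group of diffeomorphisms of $\Sigma$ whose mapping class lies in $\Gamma$.
\end{proof}

\subsection{Conformal structures}

\begin{lemma}\label{torsion}
The group $\Gamma$ is torsion-free.
\end{lemma}

\begin{proof}
An element of finite order is represented by an automorphism $h$ of some conformal structure on $\Sigma$. By Koebe's retrosection theorem, $V$ is the Kleinian manifold of a Schottky group uniformizing this structure, and the uniformization is unique up to M\"obius transformations. Since $h$ preserves the kernel of $\pi_1(\Sigma)\to\pi_1(V)$, it extends to a periodic homeomorphism of $V$. The same holds for $W$, so we obtain a periodic homeomorphism of $M$. Its class in $\mathrm{Out}(\pi_1(M))$ is determined by the mapping class of $h$, and is therefore trivial. By a theorem of Borel (see \cite{CR}), a finite group acting effectively on a closed aspherical manifold with centerless fundamental group injects into the outer automorphism group. Hence $h$ is the identity.
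\end{proof}

Thus $\Gamma$ acts freely and properly on the Teichm\"uller space $\mathcal{T}$ of $\Sigma$, and
\[
Y=\mathcal{T}/\Gamma
\]
is a manifold of dimension $6g-6$ and a $K(\Gamma,1)$. Fix a triangulation of $Y$. Pulling back the metric of $M$ defines a continuous equivariant map $\widetilde{\HH}\to\mathcal{T}$. By Proposition \ref{kpi} it descends to a weak homotopy equivalence $c:\HH\to Y$. So we may fix a continuous map
\begin{equation}\label{sigma}
\sigma:Y\to\HH\qquad\mbox{with}\qquad c\circ\sigma\simeq \mathrm{id}_Y.
\end{equation}

\subsection{Reduction to a compact set}
We regard $\Z\Gamma$-modules as local coefficient systems on $Y$. Our goal is the following.

\begin{thm}\label{detect}
There is a finite subcomplex $K\subset Y$ such that the restriction map
\[
H^k(Y;L)\to H^k(K;L)
\]
is injective for every $k\geq 0$ and every $\Z\Gamma$-module $L$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{detect}]
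By Lemma \ref{criterion}, $\Gamma$ is of type $FP_\infty$. This property passes to the finite index overgroup $\MCG(M,\Sigma)$ \cite[VIII.5.1]{Br2}. Since $Y$ is finite dimensional, $\Gamma$ has finite cohomological dimension and so is of type $FP$ \cite[VIII.6.1]{Br2}. Hence $\bigoplus_k H_k(\HH;\Z)=\bigoplus_k H_k(\Gamma;\Z)$ is finitely generated.
\end{proof}

\section{Min-max theorem}\label{minmaxsection}

Let $I^k$ be the $k$-cube, $k\geq1$, and let $\Phi:I^k\to\HH$ be a smooth family. Let $\Pi$ be the collection of families obtained from $\Phi$ by ambient isotopies that depend smoothly on $x\in I^k$ and are constant for $x\in\partial I^k$. Its width is
\[
\omega(\Pi)=\inf_{\Phi'\in\Pi}\ \max_{x\in I^k}\Area(\Phi'(x)).
\]

\begin{thm}[Min-max Theorem]\label{minmax}
Suppose that
\[
\omega(\Pi)>\max_{x\in\partial I^k}\Area(\Phi(x)).
\]
Then there are disjoint closed connected embedded minimal surfaces $F_1,\dots,F_m$ and positive integers $n_1,\dots,n_m$ with $\omega(\Pi)=\sum_i n_i\Area(F_i)$ and
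\begin{equation}\label{genus}
\sum_{F_i\ \mathrm{orientable}}n_i\,g(F_i)+\frac12\sum_{F_i\ \mathrm{nonorientable}}n_i\,(g(F_i)-1)\leq g.
\end{equation}
Here the genus of a nonorientable surface is its number of cross-caps.
\end{thm}

Existence was proved by Simon-Smith \cite{SS}. See \cite{CD} for one parameter, and the appendix of \cite{CGK} and \cite[Section 3]{KL} for several. The inequality \eqref{genus} is Ketover's \cite{K}. Put
\[
a=4\pi g+1,\qquad \HH_a=\{S\in\HH\;|\;\Area(S)<a\}.
\]

\begin{cor}[Uniform area bound]\label{compress}
For each $k\geq1$, every continuous map $\Phi:(I^k,\partial I^k)\to(\HH,\HH_a)$ is homotopic rel $\partial I^k$ to a map into $\HH_a$.
\end{cor}

\begin{proof}
The assertion depends only on the homotopy class of $\Phi$ as a map of pairs. Since $\HH_a$ is open, we may assume that $\Phi$ is smooth. It suffices to show that $\omega(\Pi)<a$. Otherwise Theorem \ref{minmax} applies. By the Gauss equation each $F_i$ has curvature at most $-1$, so $\Area(F_i)\leq-2\pi\chi(F_i)$. The right side equals $4\pi(g(F_i)-1)$ if $F_i$ is orientable, and $2\pi(g(F_i)-2)$ if not. Then \eqref{genus} gives $\omega(\Pi)\leq4\pi g<a$, a contradiction.
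\end{proof}

\section{Proof of Theorem \ref{detect}}\label{mainsection}

\subsection{Thin and thick surfaces}
Fix $\delta>0$ with $4\delta$ less than the injectivity radius of $M$. We call $S\in\HH$ \emph{thin} if some loop that is not null-homotopic in $S$ lies in an open ball of radius $\delta$ in $M$. Otherwise $S$ is \emph{thick}. Let $\mathcal{A}$ be the set of $S\in\HH$ for which some meridian of $V_S$ lies in an open ball of radius $\delta$. Define $\mathcal{B}$ in the same way using $W_S$. Both sets are open.

We use Scharlemann's ``no nesting" lemma \cite[Lemma 2.2]{S}. It says that if $S$ is a strongly irreducible Heegaard surface and $D\subset M$ is an embedded disk transverse to $S$ with $\partial D\subset S$, then $\partial D$ bounds a disk in one of the two handlebodies.

\begin{lemma}\label{labels}
The set of thin surfaces is the disjoint union of $\mathcal{A}$ and $\mathcal{B}$.
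\end{lemma}

\begin{proof}
Let $B$ be a closed ball of radius at most $4\delta$, with $\partial B$ transverse to $S$, that contains an essential loop of $S$. We claim that some circle of $S\cap\partial B$ is a meridian of $V_S$ or of $W_S$. By Scharlemann's lemma it is enough to find a circle that is essential in $S$. If there is none, remove from $S$ the outermost disks bounded by these circles. What remains is a connected surface $S_0$ of genus $g$ lying on one side of $\partial B$. It cannot lie inside, since $\pi_1(S_0)\to\pi_1(M)$ is onto. If it lies outside, then $S\cap B$ is contained in the removed disks and has no essential loop. This proves the claim.

If $S$ is thin, the claim applies to a ball of radius slightly less than $\delta$, and so $S\in\mathcal{A}\cup\mathcal{B}$. The reverse inclusion is clear.

Suppose that $S\in\mathcal{A}\cap\mathcal{B}$, with meridians $\alpha$ of $V_S$ and $\beta$ of $W_S$ in balls of radius $\delta$. They intersect, so both lie in one open ball of radius $3\delta$. Apply the claim to a slightly larger ball. We get a meridian of $V_S$ or of $W_S$ that is disjoint from both $\alpha$ and $\beta$. This contradicts strong irreducibility.
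\end{proof}

\subsection{Extension to sweepouts}
In \cite{KL} the parameter space is a cube, so a family of surfaces lifts to a family of diffeomorphisms, which can be applied to a fixed sweepout. The family $\sigma$ of \eqref{sigma} has only local lifts, and they do not agree on a spine of the handlebody. We deal with this by composing the collapses onto the different spines.

\begin{prop}\label{sweep}
There is a continuous map $\Psi:Y\times[-1,1]\to\HH$ such that for all $y\in Y$,
\[
\Psi(y,0)=\sigma(y),\qquad \Psi(y,-1)\in\mathcal{A}\cap\HH_a,\qquad\Psi(y,1)\in\mathcal{B}\cap\HH_a.
\]
\end{prop}

\begin{proof}
We construct $\Psi$ on $Y\times[-1,0]$. The other half is obtained in the same way from $W$.

Let $V^+$ be $V$ together with a small outer collar. Choose a smooth family of smooth maps $R_s:M\to M$, $s\in[0,1]$, such that:
\begin{enumerate}
\item $R_1=\mathrm{id}$, $R_s$ is a diffeomorphism for $s>0$, and $R_s(V)\subset V$ for all $s$;
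\item $R_0$ maps $V^+$ into a smooth graph;
\item $R_0$ is constant on each member of an interval of parallel nonseparating meridian disks of $V^+$.
\end{enumerate}
To obtain $R_s$, view $V$ as a coordinate ball with $g$ thin tubes attached, which leave the ball radially. First scale the cross-sections of the tubes by $s$, and then scale the ball by $s$. Each scaling is extended to $M$ by a formula $w\mapsto(1-(1-s)b)w$, where $b$ is a cutoff function that is nonincreasing in $|w|$.

Because the family is smooth up to $s=0$, there is a constant $C$ with the following properties. Each $R_s$ is $C$-Lipschitz. By (2), it multiplies the area of any surface in $V^+$ by at most $Cs$. It maps each of the disks in (3) to a set of diameter at most $Cs$.

Choose a locally finite cover $U_1,U_2,\dots$ of $Y$ by relatively compact open sets, with continuous maps $\phi_i:\overline{U}_i\to\Diff_0(M)$ satisfying $\phi_i(y)(V)=V_{\sigma(y)}$. Given $y\in Y$, let $i_1<\dots<i_m$ be the indices with $y\in U_i$. For $\mathbf{s}=(s_1,\dots,s_m)\in(0,1]^m$, set
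\[
P_j=\phi_{i_j}(y)\circ R_{s_j}\circ\phi_{i_j}(y)^{-1},\qquad S(y,\mathbf{s})=P_1\circ\dots\circ P_m(\sigma(y)).
\]
Each $P_j$ maps $V_{\sigma(y)}$ into itself. We claim that for each compact set $Y'\subset Y$ there is $\varepsilon\in(0,1)$ such that
\begin{equation}\label{small}
S(y,\mathbf{s})\in\mathcal{A}\cap\HH_a\quad\mbox{whenever } y\in Y' \mbox{ and } \min_j s_j\leq\varepsilon.
\end{equation}

For $y\in Y'$, the number $m$ and the Lipschitz constants of the maps $\phi_{i_j}(y)^{\pm1}$ and $P_j$ are uniformly bounded. Suppose that $s_j\leq\varepsilon$, and consider
\[
S'=\phi_{i_j}(y)^{-1}\circ P_{j+1}\circ\dots\circ P_m(\sigma(y))\subset V.
\]
This surface has uniformly bounded area, and $S(y,\mathbf{s})$ is the image of $R_{s_j}(S')$ under a uniformly Lipschitz diffeomorphism. So $\Area(S(y,\mathbf{s}))=O(\varepsilon)$.

Letting $s_{j+1},\dots,s_m$ increase to $1$ gives an isotopy from $S'$ to $\Sigma$ within $V$. Thus $H_1(S')\to H_1(V^+)$ is onto. Take a disk $D$ from (3) that is transverse to $S'$. Some loop on $S'$ has nonzero intersection number with $D$, so some circle of $S'\cap D$ is essential in $S'$. Its image in $S(y,\mathbf{s})$ has diameter $O(\varepsilon)$. Hence for small $\varepsilon$ all the surfaces in \eqref{small} are thin and lie in $\HH_a$.

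For fixed $y$, the set of $\mathbf{s}$ with $\min_j s_j\leq\varepsilon$ is connected. By Lemma \ref{labels}, the corresponding surfaces lie either all in $\mathcal{A}$ or all in $\mathcal{B}$. One of them is
\[
S(y,(\varepsilon,1,\dots,1))=\phi_{i_1}(y)(R_\varepsilon(\Sigma)),
\]
and it lies in $\mathcal{A}$ by (3). This proves \eqref{small}.

As $Y$ is locally compact and paracompact, there is a continuous function $\varepsilon:Y\to(0,1)$ such that $S(y,\mathbf{s})\in\mathcal{A}\cap\HH_a$ whenever $\min_j s_j\leq\varepsilon(y)$. Choose continuous functions $\chi_i:Y\to[0,1]$, supported in $U_i$, so that at each point at least one of them equals $1$. For $t\in[0,1]$ define
\[
\Psi(y,-t)=S(y,\mathbf{s}),\qquad s_j=\varepsilon(y)^{t\chi_{i_j}(y)}.
\]
This is continuous, since the factor coming from $U_i$ is the identity off the support of $\chi_i$. It has the required values at $t=0$ and $t=1$.
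\end{proof}

\subsection{Pulling tight}
The complex $Y\times[-1,1]$ is obtained from $Y\times\{\pm1\}$ by attaching the cells $\tau\times[-1,1]$, where $\tau$ runs over the simplices of $Y$. These cells have positive dimension. Apply Corollary \ref{compress} to them in order of increasing dimension, using the homotopy extension property at each stage (cf. \cite[Lemma 4.6]{Ha}). This deforms $\Psi$, rel $Y\times\{\pm1\}$, to a continuous map
\begin{equation}\label{tight}
\Psi':Y\times[-1,1]\to\HH_a.
\end{equation}
It satisfies
\begin{equation}\label{ends}
\Psi'(Y\times\{-1\})\subset\mathcal{A},\qquad\Psi'(Y\times\{1\})\subset\mathcal{B},\qquad c\circ\Psi'(\cdot,-1)\simeq\mathrm{id}_Y.
\end{equation}

Let $\mathcal{Z}$ denote the set of thick surfaces in $\HH_a$. The next two sections prove the following statements.

\begin{prop}[Thick surfaces detect cohomology]\label{ls}
Let $O\subset Y$ be an open set containing $c(\mathcal{Z})$. Then $H^k(Y;L)\to H^k(O;L)$ is injective for all $k$ and $L$.
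\end{prop}

\begin{prop}[Compactness]\label{compact}
The set $c(\mathcal{Z})$ has compact closure in $Y$.
\end{prop}

They imply Theorem \ref{detect}. Indeed, by Proposition \ref{compact} there is a finite subcomplex $K$ whose interior $O$ contains $c(\mathcal{Z})$. A class that vanishes on $K$ vanishes on $O$, and so is zero by Proposition \ref{ls}.

\section{Lusternik-Schnirelman argument}\label{lssection}

In \cite[Section 5]{KL}, a set that separates the bottom of the parameter space from the top is shown to contain a cycle homologous to the original family. We use the cohomological form of this argument. It applies to the whole of the noncompact space $Y$ at once, which is what the algebraic criterion requires.

\begin{proof}[Proof of Proposition \ref{ls}]
With $\Psi'$ as in \eqref{tight}, let $q=c\circ\Psi':Y\times[-1,1]\to Y$. All cohomology of subsets of $Y\times[-1,1]$ is taken with coefficients in $q^*L$. Consider the open sets
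\[
U=q^{-1}(O),\qquad U_-=U\cup(\Psi')^{-1}(\mathcal{A}),\qquad U_+=U\cup(\Psi')^{-1}(\mathcal{B}).
\]
Every value of $\Psi'$ is thin or belongs to $\mathcal{Z}$. So Lemma \ref{labels} gives
\[
U_-\cup U_+=Y\times[-1,1],\qquad U_-\cap U_+=U.
\]
By \eqref{ends}, we have $Y\times\{\pm1\}\subset U_\pm$.

Let $\xi\in H^k(Y;L)$ vanish on $O$. Then $q^*\xi$ vanishes on $U$. By the Mayer-Vietoris sequence there is a class $\eta\in H^k(Y\times[-1,1])$ with
\[
\eta|_{U_-}=(q^*\xi)|_{U_-},\qquad\eta|_{U_+}=0.
\]
The second equation shows that $\eta$ vanishes on the deformation retract $Y\times\{1\}$, so $\eta=0$. The first then shows that $q^*\xi$ vanishes on $Y\times\{-1\}$. The restriction of $q$ to this face is a homotopy equivalence by \eqref{ends}. Therefore $\xi=0$.
\end{proof}

\section{Removing the filigree of thick surfaces}\label{filigree}

A surface in $\mathcal{Z}$ may have arbitrarily complicated filigree of small area, so $\mathcal{Z}$ is not compact. We first show that this complexity is confined to disks, and then that it cannot drive the conformal structure to infinity.

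\subsection{Short spines}
The following is a marked version of the finiteness of ``crudely normal" surfaces used by Colding-Gabai \cite{CG} and in \cite{CGK}, \cite{I1}.

\begin{lemma}\label{spine}
Let $S_j$ be a sequence in $\mathcal{Z}$. After passing to a subsequence, there are embeddings $f_j\in\mathcal{E}$ parameterizing $S_j$, and a graph $\Theta\subset\Sigma$ whose complement is a union of open disks, such that the lengths of the graphs $f_j(\Theta)$ are uniformly bounded.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of a triangulation.}
Choose vector fields $X_1,\dots,X_N$ that span every tangent space of $M$. Let $\psi_v$ be the time-one map of $\sum v_iX_i$. Fix a closed ball $Q$ about $0\in\mathbb{R}^N$ so small that $v\mapsto\psi_v(p)$ is a submersion on $Q$ for each $p\in M$. Fix a smooth triangulation $T$ of $M$ so fine that $\psi_v(\tau)$ has diameter less than $\delta$ for each simplex $\tau$ and each $v\in Q$.

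For a simplex $\tau$ of dimension $d\in\{1,2\}$, the map $Q\times\tau\to M$ given by $(v,p)\mapsto\psi_v(p)$ is a submersion with fibers of bounded volume. So the preimage of a surface $S$ has volume at most a constant times $\Area(S)$. Applying the coarea formula to the projection of this preimage to $Q$, we get
\[
\int_Q\mathrm{vol}_{d-1}(S\cap\psi_v(\tau))\,dv\leq C\Area(S).
\]
Together with Sard's theorem, this gives a constant $n$ with the following property. For each $S\in\HH_a$ there is $v\in Q$ such that $S'=\psi_v^{-1}(S)$ is transverse to all simplices of $T$, meets the $1$-skeleton in at most $n$ points, and meets the $2$-skeleton $T^{(2)}$ in a set of length at most $n$.

\emph{Step 2: the spine.}
Now let $S\in\mathcal{Z}$. The set $S'\cap T^{(2)}$ consists of circles inside faces, together with a graph whose vertices are the points of $S'$ on the $1$-skeleton. Let $R$ be a regular neighborhood of this set in $S'$. Each component of $\overline{S'\setminus R}$ lies in a tetrahedron. Since $S$ is thick, it contains no essential loop of $S'$. In particular each circle of $\partial R$ bounds a disk in $S'$.

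Remove the interiors of the outermost such disks. This leaves a connected surface $S_0$ of genus $g$, which is a component either of $R$ or of $\overline{S'\setminus R}$. It contains essential loops, so it is a component of $R$. Thus $S_0$ is a neighborhood of a component $\Theta_0$ of $S'\cap T^{(2)}$, and $S'\setminus\Theta_0$ is a union of open disks.

The graph $\Theta_0$ has at most $n$ vertices and meets each face in disjoint arcs. So there are only finitely many possibilities for it, up to isotopy of $M$ preserving the simplices of $T$. A surface transverse to $T$ is determined near $\Theta_0$, up to such an isotopy, by $\Theta_0$ itself. Hence there are only finitely many isotopy classes of cooriented pairs $(S_0,\Theta_0)$.

\emph{Step 3: the disks.}
Suppose that two surfaces $S'$ and $S''$ obtained in this way give the same isotopy class of pairs. After an ambient isotopy they agree along a neighborhood of $S_0$ in each. Remove from $M$ a thin product neighborhood of $S_0$, and call the result $E$. The remaining parts of $S'$ and $S''$ are two systems of disjoint properly embedded disks in $E$ with the same boundary.

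The manifold $E$ is irreducible. Indeed, a sphere in $E$ bounds a ball in $M$, and this ball cannot contain $S_0$ because $\pi_1(S_0)\to\pi_1(M)$ is onto. By the usual innermost disk argument, the two systems are isotopic in $E$ rel boundary. So an element of $\Diff_0(M)$ takes $S'$ to $S''$, respecting the coorientations and the distinguished graphs.

Pass to a subsequence of the $S_j$ along which the isotopy class in Step 2 is constant. Parameterize one of the surfaces $S_j'$ by an element of $\mathcal{E}$, and let $\Theta$ be the preimage of its distinguished graph. Composing with the diffeomorphisms from Step 3, and then with the maps $\psi_{v_j}$, gives the embeddings $f_j$. The length bound holds because the maps $\psi_v$ are uniformly Lipschitz.
\end{proof}

\subsection{Bounding the conformal structure}
For a Riemannian metric $h$ on $\Sigma$, let $\ell_h(\alpha)$ be the least length of a curve freely homotopic to $\alpha$. Write $i(\alpha,\beta)$ for the geometric intersection number. We need a standard estimate.

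\begin{lemma}\label{intersection}
Suppose that every essential loop in $(\Sigma,h)$ has length at least $2\delta$. Then for essential simple closed curves $\alpha$ and $\beta$,
\[
i(\alpha,\beta)\leq\Big(\frac{\ell_h(\alpha)}{\delta}+1\Big)\Big(\frac{\ell_h(\beta)}{\delta}+1\Big).
\]
\end{lemma}

\begin{proof}
We may assume that the classes are distinct. Represent them by shortest closed geodesics, which meet transversally. Cut each geodesic into as few half-open arcs of length less than $\delta$ as possible. Suppose that an arc of $\alpha$ meets an arc of $\beta$ twice. The two subarcs between these intersections form a loop of length less than $2\delta$, so they are homotopic rel endpoints. Replacing the longer subarc by the other one gives a shortest representative of $\alpha$ or $\beta$ with a corner, which is impossible. So each pair of arcs meets at most once.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
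Given a sequence $S_j\in\mathcal{Z}$, take $f_j$ and $\Theta$ as in Lemma \ref{spine}. Let $h_j$ be the metric induced on $\Sigma$ by $f_j$, and let $z_j\in\mathcal{T}$ be its conformal class. Then $z_j$ projects to $c(S_j)$, so it suffices to show that the $z_j$ lie in a compact subset of $\mathcal{T}$.

Each $h_j$ has area less than $a$. By thickness, its essential loops have length at least $2\delta$. The extremal length $\Ext_z(\alpha)$ is the supremum of $\ell_h(\alpha)^2/\Area(h)$ over metrics $h$ in the class $z$. So for every essential simple closed curve $\alpha$,
\begin{equation}\label{ext}
4\delta^2\leq\ell_{h_j}(\alpha)^2\leq a\Ext_{z_j}(\alpha).
\end{equation}
By the collar lemma, this lower bound on extremal lengths bounds the hyperbolic systole of $z_j$ from below. Mumford's compactness theorem \cite{Mu} then gives $\gamma_j\in\Mod(\Sigma)$ such that the points $\gamma_j^{-1}z_j$ lie in a compact subset of $\mathcal{T}$. It remains to see that the $\gamma_j$ take only finitely many values.

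Fix a finite set $\mathcal{C}$ of simple closed curves that fills $\Sigma$. For $\beta\in\mathcal{C}$, the numbers $\Ext_{z_j}(\gamma_j\beta)=\Ext_{\gamma_j^{-1}z_j}(\beta)$ are bounded. By \eqref{ext}, so are the lengths $\ell_{h_j}(\gamma_j\beta)$. On the other hand, each $\alpha\in\mathcal{C}$ is homotopic to a fixed edge loop in $\Theta$, so the lengths $\ell_{h_j}(\alpha)$ are bounded by Lemma \ref{spine}. Lemma \ref{intersection} now gives
\[
\sup_j\ \max_{\alpha,\beta\in\mathcal{C}}\ i(\alpha,\gamma_j\beta)<\infty.
\]
Only finitely many simple closed curves, up to isotopy, have intersection numbers below a given bound with the filling set $\mathcal{C}$. Also, the stabilizer of $\mathcal{C}$ in $\Mod(\Sigma)$ is finite. Thus the set of the $\gamma_j$ is finite.
\end{proof}

Theorem \ref{detect}, and with it Theorem \ref{main}, is now proved.

\section{Appendix}

The following consequence of the finiteness criterion of Bieri-Eckmann \cite{BE} and Brown \cite{Br1} was used in Section \ref{space}. We recall the short proof.

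\begin{lemma}\label{criterion}
Let $Y$ be a $K(\Gamma,1)$ complex with a finite subcomplex $K$ such that $H^k(Y;L)\to H^k(K;L)$ is injective for all $k$ and all $\Z\Gamma$-modules $L$. Then $\Gamma$ is of type $FP_\infty$.
\end{lemma}

\begin{proof}
The cellular cochain groups of $K$ are finite sums of copies of $L$, so $H^k(K;-)$ commutes with direct limits. Direct limits preserve injections. Hence, for any directed system of modules $L_\lambda$,
\begin{equation}\label{limit}
\varinjlim L_\lambda=0\quad\Longrightarrow\quad\varinjlim H^k(\Gamma;L_\lambda)=0.
\end{equation}

Suppose inductively that we have an exact sequence
\[
0\to\Omega\to P_{k-1}\to\dots\to P_0\to\Z\to0
\]
in which each $P_i$ is finitely generated and free. For $k=1$ we take $P_0=\Z\Gamma$. The group $H^k(\Gamma;L)$ is the quotient of $\mathrm{Hom}_\Gamma(\Omega,L)$ by the homomorphisms that extend to $P_{k-1}$.

Let $\Omega_\lambda$ run over the finitely generated submodules of $\Omega$, and put $L_\lambda=\Omega/\Omega_\lambda$. This system has limit zero, and the quotient maps $\Omega\to L_\lambda$ define compatible classes in $H^k(\Gamma;L_\lambda)$. By \eqref{limit}, one of these classes vanishes. The corresponding quotient map extends to a surjection $P_{k-1}\to\Omega/\Omega_\lambda$. So $\Omega/\Omega_\lambda$ is finitely generated, and therefore $\Omega$ is too. Mapping a finitely generated free module $P_k$ onto $\Omega$ continues the induction.
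\end{proof}

\end{document}
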